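\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{1-A}
\newtheorem{theoremb}{Theorem}
\renewcommand{\thetheoremb}{1-B}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\set}[1]{\mathscr{#1}}
\newcommand{\zt}{\tilde{\mathbf{z}}}
\newcommand{\Ht}{\tilde{\mathscr{H}}}

\begin{document}

\title{Entropy Conjugacy: a Conservation Law, an Ideal Class and a Disproof of Bowen's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two shifts are entropy conjugate if they become topologically conjugate after an invariant set of less than full Bowen entropy is deleted from each. Bowen conjectured in 1973 that mixing shifts of finite type with equal entropy are always entropy conjugate. Boyle, Buzzi and McGoff proved this for shifts that also have the same left ideal class. We show that: (1) every entropy conjugacy preserves the left ideal class, so that Bowen's conjecture is false, already for $2\times 2$ matrices; and, (2) the entropy and the left ideal class therefore form a complete invariant for mixing shifts of finite type, and likewise for mixing sofic shifts.
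\end{abstract}

%======================================================================
\section{Introduction}\label{Sec:1}

Let $\set{X}$ be a two-sided shift space over a finite alphabet. Bowen~\cite{Bowen73} assigned an entropy $h(E)$ to every subset $E$ of $\set{X}$; up to a normalisation, it is the Hausdorff dimension of the set of futures $x_0x_1x_2\ldots$ of the points in $E$. He called two systems $\set{X}$ and $\set{Y}$ \emph{entropy conjugate} if there is a shift-commuting homeomorphism between invariant Borel sets $\set{X}'\subseteq\set{X}$ and $\set{Y}'\subseteq\set{Y}$ for which $h(\set{X}\setminus\set{X}')<h(\set{X})$ and $h(\set{Y}\setminus\set{Y}')<h(\set{Y})$. In the same paper he conjectured that any two mixing shifts of finite type with equal entropy are entropy conjugate.

The conjecture asks how much of a shift of finite type can be recoded, continuously and without loss, when nothing but its entropy is known. For several other notions of a negligible set, entropy is known to be the only obstruction. This is the content of the theorems of Adler and Marcus~\cite{AM}, Keane and Smorodinsky~\cite{KS}, and Boyle, Buzzi and G\'omez~\cite{BBG}. The usual way to build such a code is to cut each sequence at the occurrences of a marker word and recode the pieces. This does not give an entropy conjugacy. The code is undefined on sequences whose past contains no marker, and these sequences have full Bowen entropy because $h$ only sees the future.

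The best result towards the conjecture is due to Boyle, Buzzi and McGoff~\cite{BBM}. They proved it under the extra hypothesis that the two shifts have the same \emph{left ideal class}, an arithmetic invariant studied by Boyle, Marcus and Trow~\cite{BMT}. Each value of the entropy admits only finitely many ideal classes, so the conjecture holds ``up to finite index.'' We know of no later work that decides whether shifts from different ideal classes can be entropy conjugate.

Obstructions have been found in neighbouring problems, but under stronger assumptions on the code. Krieger~\cite{Krieger83} and Schmidt~\cite{Schmidt} obtained invariants for finitary codes with finite expected coding length. Salo~\cite{Salo} showed that a conjugacy between infinite transitive shifts of finite type with their periodic points removed comes from a conjugacy of the whole shifts. Neither assumption is available in Bowen's setting: no moment of the coding length is assumed finite, and the deleted set may be a dense $G_\delta$ that contains every eventually periodic point. We prove that the left ideal class is nevertheless an invariant of entropy conjugacy. This disproves Bowen's conjecture, and it shows that the sufficient condition of~\cite{BBM} is also necessary.

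One step of the proof resembles an argument in the work of Timo, Blackmore and Hanlen on word-valued sources~\cite[Lem.~8 and its proof]{TBH}. A variable-length code has two time scales, one for its input and one for its output. They mark the instants of one scale inside the other with a $\{0,1\}$-valued function. An average on one scale then becomes a weighted average on the other, and the conversion factor is the density of the marks, \emph{whatever is being averaged}. We show that an entropy conjugacy contains a variable-length code, which acts on finite words pasted into a suitable background sequence. Lemma~\ref{Lem:Weighted} is the corresponding change of time scale, with averages along one realisation replaced by counts of words. Because its conversion factor does not depend on the set being counted, a certain measure is conserved up to one constant, and the values of this measure determine the ideal class. No theorem of~\cite{TBH} is needed.

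Section~\ref{Sec:2} fixes the notation. The conservation law (Theorem~\ref{The:Conservation}) is stated in Section~\ref{Sec:3} and translated into the language of ideal classes (Theorem~\ref{The:Ideal}) in Section~\ref{Sec:4}. Section~\ref{Sec:5} gives the classification (Theorem~\ref{The:Classification}) and the counterexamples. The proofs occupy Sections~\ref{Sec:6} and~\ref{Sec:7}.

%======================================================================
\section{Shifts of Finite Type $\&$ Entropy Conjugacy}\label{Sec:2}

We first describe the shifts by matrices, and then recall Bowen's definitions. Background on symbolic dynamics may be found in~\cite{LM}.

\subsection{A Matrix Model for $\set{X}$}

Let $A$ be a square matrix of non-negative integers. We assume that $A$ is primitive (some power is strictly positive) and that its spectral radius $\lambda_A$ exceeds $1$. Form the directed graph with $A_{ij}$ edges from vertex $i$ to vertex $j$. A \emph{word} is a non-empty finite path $w$; its length, initial vertex and terminal vertex are written $|w|$, $i(w)$ and $t(w)$.

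Let $\set{X}_A$ be the compact space of bi-infinite edge paths $\mbf{x}=\ldots x_{-1}x_0x_1\ldots$, and let $T$ be the left shift, $(T\mbf{x})_k=x_{k+1}$. We write $x_{[a,b)}$ for the word $x_a\ldots x_{b-1}$. Every mixing shift of finite type with more than one point is topologically conjugate to some $(\set{X}_A,T)$, and the topological entropy of this system is $\log\lambda_A$. A \emph{subshift} is a closed set $\set{Z}$ with $T\set{Z}=\set{Z}$.

By the Perron--Frobenius theorem, there are a positive row vector $\ell$ and a positive column vector $r$ such that $\ell A=\lambda_A\ell$, $Ar=\lambda_Ar$ and
\begin{equation}\label{Eqn:PF}
\lim_{n\to\infty}\lambda_A^{-n}\,(A^n)_{ij}=r_i\,\ell_j
\end{equation}
for all $i$ and $j$. Put $\kappa=\max_i r_i/\min_i r_i$. The letter $B$ will denote a second matrix of the same kind, with eigenvectors $\tilde{\ell}$ and $\tilde{r}$. Until Corollary~\ref{Cor:Sofic}, and throughout Section~\ref{Sec:6}, we abbreviate $\set{X}=\set{X}_A$ and $\set{Y}=\set{X}_B$.

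\subsection{Bowen's Entropy $\&$ Bowen's Conjecture}

For a set of words $\set{W}$ and a number $s>0$, let
\begin{equation*}
\|\set{W}\|_s=\sum_{w\in\set{W}}e^{-s|w|}\ .
\end{equation*}
Say that $\set{W}$ \emph{covers} $E\subseteq\set{X}$ if every $\mbf{x}\in E$ satisfies $x_{[0,|w|)}=w$ for some $w\in\set{W}$.

\medskip

\begin{definition}[Bowen Entropy]
The entropy $h(E)$ is the infimum of those $s>0$ for which $E$ has covers $\set{W}$ with $\|\set{W}\|_s$ arbitrarily small.
\end{definition}

\medskip

This is the definition of~\cite{Bowen73} specialised to shifts\footnote{Bowen takes a supremum over finite open covers. The partitions by the coordinates in $[-k,k]$ are cofinal among these. They all give the same value, because a word on $[0,n)$ has boundedly many extensions to $[-k,n+k)$.}, and it applies to any shift space. We use the following properties from~\cite{Bowen73}: $h$ is preserved by topological conjugacies; $h(TE)=h(E)$; $h(\bigcup_nE_n)=\sup_nh(E_n)$; and, $h(\set{X})$ is the topological entropy.

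\medskip

\begin{definition}[Entropy Conjugacy]\label{Def:EC}
An entropy conjugacy from $\set{X}$ to $\set{Y}$ is a map $\Phi:\set{X}'\to\set{Y}'$ such that:
\begin{enumerate}
\item[(i)] $\set{X}'\subseteq\set{X}$ and $\set{Y}'\subseteq\set{Y}$ are Borel sets with\footnote{Asking only for $T\set{X}'\subseteq\set{X}'$ and $T\set{Y}'\subseteq\set{Y}'$ gives the same relation. In that case $\Phi$ maps $\bigcap_{n\geq0}T^n\set{X}'$ onto $\bigcap_{n\geq0}T^n\set{Y}'$, and these two sets satisfy (i) and (ii).} $T\set{X}'=\set{X}'$ and $T\set{Y}'=\set{Y}'$,
\item[(ii)] $h(\set{X}\setminus\set{X}')<h(\set{X})$ and $h(\set{Y}\setminus\set{Y}')<h(\set{Y})$, and
\item[(iii)] $\Phi$ is a homeomorphism for the relative topologies, and $\Phi\circ T=T\circ\Phi$.
\end{enumerate}
\end{definition}

\medskip

Bowen's conjecture is that such a map exists whenever $\lambda_A=\lambda_B$.

%======================================================================
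\section{A Conservation Law}\label{Sec:3}

For $\mbf{x}\in\set{X}$ and an integer $k$, let
\begin{equation*}
[\mbf{x}]_k=\big\{\mbf{x}'\in\set{X}\ :\ x'_n=x_n\text{ for all }n\geq k\big\}\ .
\end{equation*}
This compact set is obtained by fixing the future from time $k$ onwards and leaving the past free. The \emph{stable set} of a point $\mbf{z}$ is $\set{S}(\mbf{z})=\bigcup_k[\mbf{z}]_k$. Let $\set{R}(\mbf{z})$ be the collection of finite unions of sets $[\mbf{x}]_k$ with $\mbf{x}\in\set{S}(\mbf{z})$. Equivalently, $V\in\set{R}(\mbf{z})$ if and only if $V$ is a relatively clopen subset of $[\mbf{z}]_m$ for some $m$; the same is then true for all larger $m$.

Define
\begin{equation}\label{Eqn:Nu}
\nu_A\big([\mbf{x}]_k\big)=\lambda_A^{k}\,\ell_{i(x_k)}\ .
\end{equation}
Each $V\in\set{R}(\mbf{z})$ is a finite disjoint union of sets $[\mbf{x}]_k$ with a common, sufficiently negative, index $k$. Since $\ell A=\lambda_A\ell$, the sum of~\eqref{Eqn:Nu} over these sets does not depend on $k$. Thus $\nu_A$ extends to an additive function on $\set{R}(\mbf{z})$, which is positive on non-empty sets. It is the familiar stable-leaf measure of the measure of maximal entropy~\cite{BM,Krieger80}. The measure $\nu_B$ is defined on stable sets of $\set{Y}$ in the same way.

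\medskip

\begin{theorema}\label{The:Conservation}
{\em If $\Phi:\set{X}'\to\set{Y}'$ is an entropy conjugacy, then $\lambda_A=\lambda_B$, and there exist a point $\mbf{z}\in\set{X}'$ and a constant $C>0$ with the following properties.
\begin{enumerate}
\item[(i)] $\set{S}(\mbf{z})\subseteq\set{X}'$, $\set{S}(\Phi\mbf{z})\subseteq\set{Y}'$, and $V\mapsto\Phi V$ is a bijection from $\set{R}(\mbf{z})$ onto $\set{R}(\Phi\mbf{z})$.
\item[(ii)] $\nu_B(\Phi V)=C\,\nu_A(V)$ for every $V\in\set{R}(\mbf{z})$.
\end{enumerate}}
\end{theorema}

\medskip

The equality $\lambda_A=\lambda_B$ goes back to Bowen~\cite{Bowen73}; it also falls out of our proof.

%======================================================================
\section{Ideal Classes}\label{Sec:4}

Theorem~\ref{The:Conservation} has an arithmetic consequence that makes no mention of $\Phi$ or $\mbf{z}$. Let $\set{I}_A$ be the additive subgroup of $\mathbb{R}$ generated by the numbers $\lambda_A^k\ell_i$, where $k$ runs over the integers and $i$ over the vertices.

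\medskip

\begin{definition}[Left Ideal Class]
Two matrices $A$ and $B$ with $\lambda_A=\lambda_B$ have the same left ideal class if $\set{I}_B=C\set{I}_A$ for some $C>0$.
\end{definition}

\medskip

This agrees with the definition used in~\cite{BMT,BBM}. Indeed, $\lambda=\lambda_A$ is an algebraic integer, so it is a unit of the ring $\mathbb{Z}[1/\lambda]$. The vector $\ell$ can be rescaled to have entries in this ring, and $\set{I}_A$ is then the ideal generated by those entries. Two non-zero ideals are proportional over $\mathbb{R}$ exactly when they lie in the same ideal class.

\medskip

\begin{theoremb}\label{The:Ideal}
{\em If $\set{X}_A$ and $\set{X}_B$ are entropy conjugate, then $\lambda_A=\lambda_B$, and $A$ and $B$ have the same left ideal class.}
\end{theoremb}

%======================================================================
\section{A Classification}\label{Sec:5}

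We recall the known converse of Theorem~\ref{The:Ideal} in Subsection~\ref{Sec:5a}, and draw the consequences in Subsection~\ref{Sec:5b}.

\subsection{A Sufficient Condition}\label{Sec:5a}

\begin{proposition}[Boyle, Buzzi $\&$ McGoff~\cite{BBM}]\label{Pro:BBM}
{\em Two mixing shifts of finite type with equal entropy and equal left ideal class are entropy conjugate.}
\end{proposition}

\medskip

This proposition is used only for the ``if'' parts of Theorem~\ref{The:Classification} and Corollary~\ref{Cor:Sofic}. The counterexamples do not depend on it.

\subsection{A Complete Invariant $\&$ Counterexamples}\label{Sec:5b}

\setcounter{theorem}{1}
\begin{theorem}\label{The:Classification}
{\em The shifts $\set{X}_A$ and $\set{X}_B$ are entropy conjugate if and only if $\lambda_A=\lambda_B$ and $A$ and $B$ have the same left ideal class.}
\end{theorem}

\medskip

In particular, entropy conjugacy is transitive on mixing shifts of finite type, which is not evident from Definition~\ref{Def:EC}. The first corollary settles Bowen's conjecture. Its matrices, like the matrix in Corollary~\ref{Cor:Many} (ii), are familiar examples from the theory of shift equivalence~\cite[Chap.~7]{LM}.

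\medskip

\begin{corollary}\label{Cor:False}
{\em The mixing shifts of finite type given by
\begin{equation*}
A=\begin{pmatrix}4&1\\1&0\end{pmatrix}\qquad\text{and}\qquad B=\begin{pmatrix}3&2\\2&1\end{pmatrix}
\end{equation*}
both have entropy $\log(2+\sqrt5)$, but they are not entropy conjugate. Bowen's conjecture is false.}
\end{corollary}

\medskip

The second corollary shows that the finite index in~\cite{BBM} has no uniform bound, even when the periodic point counts are fixed, and that entropy conjugacy can detect the direction of time.

\medskip

\begin{corollary}\label{Cor:Many}
{\em \
\begin{enumerate}
\item[(i)] For every $k$ there are $k$ mixing shifts of finite type, no two of which are entropy conjugate, that have the same entropy and the same number of periodic points of each period.
\item[(ii)] If $A=\left(\begin{smallmatrix}19&5\\4&1\end{smallmatrix}\right)$, then $(\set{X}_A,T)$ is not entropy conjugate to its inverse $(\set{X}_A,T^{-1})$.
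\end{enumerate}}
\end{corollary}

\medskip

The classification extends to sofic shifts, which are the label sequences of finite labelled graphs. A mixing sofic shift of positive entropy has a canonical presentation, its \emph{left Fischer cover} (see~\cite[Sec.~3.3]{LM}, with time reversed). This is a labelled graph with a primitive matrix in which edges with the same terminal vertex have distinct labels. Moreover, there is a word $m$ of the shift such that all paths labelled $m$ begin at the same vertex.

\medskip

\begin{corollary}\label{Cor:Sofic}
{\em Two mixing sofic shifts of positive entropy are entropy conjugate if and only if they have equal entropy and the matrices of their left Fischer covers have the same left ideal class.}
\end{corollary}

%======================================================================
\section{Proof of Theorem~1}\label{Sec:6}

Subsections~\ref{Sec:6a} and~\ref{Sec:6b} find a background sequence $\mbf{z}$, Subsection~\ref{Sec:6c} extracts a variable-length code from $\Phi$, and Subsection~\ref{Sec:6d} compares its two time scales. Theorems~\ref{The:Conservation} and~\ref{The:Ideal} are deduced in Subsections~\ref{Sec:6e} and~\ref{Sec:6f}.

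Fix an entropy conjugacy $\Phi:\set{X}'\to\set{Y}'$. The statement of Theorem~\ref{The:Conservation} is symmetric under replacing $\Phi$ by $\Phi^{-1}$, so we may assume that $\lambda_A\geq\lambda_B$. Write $\lambda=\lambda_A$, and fix $s>0$ with
\begin{equation}\label{Eqn:s}
\max\big\{h(\set{X}\setminus\set{X}'),\ h(\set{Y}\setminus\set{Y}')\big\}<s<\log\lambda\ .
\end{equation}
Both deleted sets then have covers $\set{W}$ with $\|\set{W}\|_s$ as small as we please.

\subsection{Avoiding Sparse Sets of Words}\label{Sec:6a}

A sufficiently sparse set of words can be avoided altogether. For full shifts this is well known; see Rumyantsev and Ushakov~\cite{RU}, Miller~\cite{Miller} and Pavlov~\cite{Pavlov}. We include the standard counting proof, weighted by $r$.

\medskip

\begin{lemma}\label{Lem:Avoid}
{\em Let $\delta=(\lambda e^{-s}-1)/\kappa>0$. If $\|\set{W}\|_s\leq\delta$, then the points of $\set{X}$ in which no member of $\set{W}$ occurs form a non-empty subshift.}
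\end{lemma}

\medskip

\begin{IEEEproof}
The set is closed and invariant, so only non-emptiness needs proof. Call a path \emph{clean} if no member of $\set{W}$ occurs in it, and regard vertices as clean paths of length zero. Give a path $u$ the weight $r_{t(u)}$, and let $a_n$ be the total weight of the clean paths of length $n$.

The one-edge extensions of these paths have total weight $\lambda a_n$, because $Ar=\lambda r$. An extension that is not clean has the form $vw$, where $w\in\set{W}$ and $v$ is clean of length $n+1-|w|$. Its weight is at most $\kappa$ times that of $v$. Hence
\begin{equation*}
\lambda a_n\leq a_{n+1}+\kappa\sum_{w\in\set{W},\ |w|\leq n+1}a_{n+1-|w|}\ .
\end{equation*}
Suppose that $a_{j+1}\geq e^sa_j$ for all $j<n$; this is vacuous for $n=0$. Then $a_{n+1-|w|}\leq e^{-s(|w|-1)}a_n$, and so
\begin{equation*}
a_{n+1}\geq(\lambda-\kappa e^s\delta)\,a_n=e^sa_n\ .
\end{equation*}
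By induction, $a_n>0$ for all $n$. There are therefore arbitrarily long clean paths, and compactness gives a bi-infinite one.
\end{IEEEproof}

\subsection{Subshifts $\&$ Complete Stable Sets}\label{Sec:6b}

The set $\set{X}'$ need not contain a periodic point. The strict inequalities in~\eqref{Eqn:s} do, however, force it to contain a subshift together with all of its stable sets, and we can arrange the same for the image.

\medskip

\begin{lemma}\label{Lem:Subshift}
{\em There is a non-empty subshift $\set{Z}\subseteq\set{X}'$ such that $\set{S}(\mbf{z})\subseteq\set{X}'$ and $\set{S}(\Phi\mbf{z})\subseteq\set{Y}'$ for every $\mbf{z}\in\set{Z}$.}
\end{lemma}

\medskip

\begin{IEEEproof}
Choose a cover $\set{W}_1$ of $\set{X}\setminus\set{X}'$ with $\|\set{W}_1\|_s<\delta/2$. Let $\set{Z}_1$ be the non-empty subshift that avoids $\set{W}_1$. If $\mbf{z}\in\set{Z}_1$ and $\mbf{x}\in[\mbf{z}]_k$, then the future of $T^k\mbf{x}$ does not begin with a member of $\set{W}_1$. Thus $T^k\mbf{x}\in\set{X}'$, and $\mbf{x}\in\set{X}'$ by invariance. We have shown that
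\begin{equation}\label{Eqn:Z1}
\set{S}(\mbf{z})\subseteq\set{X}'\quad\text{for all }\mbf{z}\in\set{Z}_1\ .
\end{equation}

In particular, $\set{Z}_1\subseteq\set{X}'$. The set $\Phi\set{Z}_1$ is compact, so $\Phi^{-1}$ is uniformly continuous on it. Hence there is an $R$ such that, for $\mbf{z}\in\set{Z}_1$, the symbol $z_k$ is a fixed function of the symbols of $\Phi\mbf{z}$ in positions $k-R,\ldots,k+R$.

Now choose a cover $\set{W}'$ of $\set{Y}\setminus\set{Y}'$ with
\begin{equation*}
\|\set{W}'\|_s<e^{-2Rs}\min\{1,\delta/2\}\ .
\end{equation*}
Every $w\in\set{W}'$ has length greater than $2R$. If $w$ occurs in some point of $\Phi\set{Z}_1$, let $\hat{w}$ be the word of length $|w|-2R$ obtained by sliding the above function along $w$. Whenever $\mbf{z}\in\set{Z}_1$ and $w$ occurs in $\Phi\mbf{z}$, the word $\hat{w}$ occurs in $\mbf{z}$. The set $\set{W}_2$ of all these words $\hat{w}$ satisfies $\|\set{W}_2\|_s\leq e^{2Rs}\|\set{W}'\|_s<\delta/2$.

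By Lemma~\ref{Lem:Avoid}, the subshift $\set{Z}\subseteq\set{Z}_1$ that avoids $\set{W}_1\cup\set{W}_2$ is non-empty. For $\mbf{z}\in\set{Z}$, no member of $\set{W}'$ occurs in $\Phi\mbf{z}$. The argument that gave~\eqref{Eqn:Z1} now gives $\set{S}(\Phi\mbf{z})\subseteq\set{Y}'$.
\end{IEEEproof}

\medskip

From now on we fix $\set{Z}$ and a point $\mbf{z}\in\set{Z}$, and we write $\zt=\Phi\mbf{z}$.

\subsection{A Variable-Length Code $\&$ its Two Time Scales}\label{Sec:6c}

Although $\Phi$ need not be uniformly continuous, it has a bounded coding window wherever its input looks like $\mbf{z}$. For each integer $n$, let
\begin{align*}
\set{H}_n&=\big\{\mbf{x}\in\set{S}(\mbf{z})\ :\ x_k=z_k\text{ for all }k<-n\big\}\ ,\\
\Ht_n&=\big\{\mbf{y}\in\set{S}(\zt)\ :\ y_k=\tilde{z}_k\text{ for all }k<-n\big\}\ .
\end{align*}
A point of $\set{H}_n$ is a finite word pasted into $\mbf{z}$, starting no earlier than time $-n$.

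\medskip

\begin{lemma}\label{Lem:Code}
{\em There is an integer $N\geq1$ such that, for all integers $m$ and $n$,
\begin{align}
\label{Eqn:Right}
\Phi[\mbf{z}]_m&\subseteq[\zt]_{m+N}\ , & \Phi^{-1}[\zt]_m&\subseteq[\mbf{z}]_{m+N}\ ,\\
\label{Eqn:Left}
\Phi\set{H}_n&\subseteq\Ht_{n+N}\ , & \Phi^{-1}\Ht_n&\subseteq\set{H}_{n+N}\ .
\end{align}
Furthermore, $V\mapsto\Phi V$ is a bijection from $\set{R}(\mbf{z})$ onto $\set{R}(\zt)$.}
\end{lemma}

\medskip

\begin{IEEEproof}
By continuity, each point of $\set{Z}$ lies in a cylinder set on whose intersection with $\set{X}'$ the symbol $(\Phi\mbf{x})_0$ is constant. Finitely many of these cylinders cover $\set{Z}$. Choose $N$ so that they all depend only on the coordinates in $[-N,N]$. Since every shift of $\mbf{z}$ lies in $\set{Z}$, we obtain the following for each integer $k$: if $\mbf{x}\in\set{X}'$ agrees with $\mbf{z}$ on $[k-N,k+N]$, then $(\Phi\mbf{x})_k=\tilde{z}_k$.

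After enlarging $N$, the same holds for $\Phi^{-1}$ and $\zt$, because $\Phi\set{Z}$ is also a subshift. By Lemma~\ref{Lem:Subshift}, $\Phi$ is defined on all of $\set{S}(\mbf{z})$ and $\Phi^{-1}$ on all of $\set{S}(\zt)$. The inclusions~\eqref{Eqn:Right} and~\eqref{Eqn:Left} follow.

Let $V$ be clopen in $[\mbf{z}]_m$. Then $V$ is also clopen in $[\mbf{z}]_{m+2N}$. By~\eqref{Eqn:Right}, $\Phi V$ is the preimage of $V$ under the continuous map $\Phi^{-1}:[\zt]_{m+N}\to[\mbf{z}]_{m+2N}$. It is therefore clopen in $[\zt]_{m+N}$, so $\Phi V\in\set{R}(\zt)$. The same argument applies to $\Phi^{-1}$.
\end{IEEEproof}

\medskip

Thus $\Phi$ acts as a bijective variable-length code on pasted words, and it moves each end of a word by at most $N$ places. The families $(\set{H}_n)$ and $(\Ht_n)$ are its input and output time scales. Counting on either scale recovers the corresponding leaf measure.

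\medskip

\begin{lemma}\label{Lem:Count}
{\em For non-empty $V\in\set{R}(\mbf{z})$ and $\tilde{V}\in\set{R}(\zt)$, as $n\to\infty$,
\begin{align}
\label{Eqn:Count-X}
|V\cap\set{H}_n|&=\big(1+o(1)\big)\ r_{i(z_{-n})}\ \lambda_A^n\ \nu_A(V)\ ,\\
\label{Eqn:Count-Y}
|\tilde{V}\cap\Ht_n|&=\big(1+o(1)\big)\ \tilde{r}_{i(\tilde{z}_{-n})}\ \lambda_B^n\ \nu_B(\tilde{V})\ .
\end{align}}
\end{lemma}

\medskip

\begin{IEEEproof}
By additivity, it suffices to treat $V=[\mbf{v}]_k$. When $n+k>0$, the points of $V\cap\set{H}_n$ correspond to the paths of length $n+k$ from $i(z_{-n})$ to $i(v_k)$. Now apply~\eqref{Eqn:PF} and~\eqref{Eqn:Nu}, noting that there are only finitely many vertices. The proof of~\eqref{Eqn:Count-Y} is identical.
\end{IEEEproof}

\subsection{Weighted Counts $\&$ Density}\label{Sec:6d}

Lemmas~\ref{Lem:Code} and~\ref{Lem:Count} show only that $\nu_B(\Phi V)/\nu_A(V)$ is bounded above and below. To prove that it is constant, we must account exactly for the movement of the left end of each word. We will do so with a $\{0,1\}$-valued mark placed at that end. The next lemma, which is the heart of the proof, says that the density of such marks is the same in every $V$.

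By compactness, choose integers $n_j\to\infty$ and a point $\mbf{z}^*\in\set{Z}$ such that $T^{-n_j}\mbf{z}\to\mbf{z}^*$.

\medskip

\begin{lemma}\label{Lem:Weighted}
{\em For every continuous function $g:\set{X}'\to\{0,1\}$, there is a constant $d_g\geq0$ such that
\begin{equation}\label{Eqn:Weighted}
\lim_{j\to\infty}\ \lambda^{-n_j}\sum_{\mbf{x}\in V\cap\set{H}_{n_j}}g\big(T^{-n_j}\mbf{x}\big)=d_g\,\nu_A(V)
\end{equation}
for all $V\in\set{R}(\mbf{z})$.}
\end{lemma}

\medskip

\begin{IEEEproof}
We first approximate $g$ from above and below by functions of finitely many symbols, and we then count.

Let $q=i(z_0^*)$, and let $\set{U}$ be the set of points of $\set{X}$ that agree with $\mbf{z}^*$ at all negative times. For each word $w$ with $i(w)=q$, put
\begin{equation*}
\pi(w)=\lambda^{-|w|}\,\frac{r_{t(w)}}{r_q}\ .
\end{equation*}
Since $Ar=\lambda r$, these numbers are consistent. They define a Borel probability measure $\pi$ on $\set{U}$, under which $\pi(w)$ is the probability that $x_{[0,|w|)}=w$. By~\eqref{Eqn:s} we have $\pi(w)\leq\kappa e^{-s|w|}$. Hence $\pi(\set{U}\setminus\set{X}')\leq\kappa\|\set{W}\|_s$ for every cover $\set{W}$ of $\set{X}\setminus\set{X}'$, and therefore
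\begin{equation}\label{Eqn:Null}
\pi(\set{U}\setminus\set{X}')=0\ .
\end{equation}

For a word $w$ of length $M$ with $i(w)=q$, define
\begin{equation*}
\langle w\rangle=\big\{\mbf{x}\in\set{X}'\ :\ x_{[-M,0)}=z^*_{[-M,0)}\text{ and }x_{[0,M)}=w\big\}\ .
\end{equation*}
This set is non-empty, by~\eqref{Eqn:Null} and $\pi(w)>0$. Let $g^-(w)$ and $g^+(w)$ be the minimum and maximum of $g$ on $\langle w\rangle$. If $\mbf{x}\in\set{U}\cap\set{X}'$, then the sets $\langle x_{[0,M)}\rangle$ form a neighbourhood base at $\mbf{x}$ in $\set{X}'$. By continuity, $g^\pm(x_{[0,M)})\to g(\mbf{x})$ as $M\to\infty$. Equation~\eqref{Eqn:Null} and bounded convergence now give
\begin{equation}\label{Eqn:Sandwich}
d_M^\pm:=\sum_{|w|=M,\ i(w)=q}\pi(w)\,g^\pm(w)\ \longrightarrow\ \int g\,d\pi\qquad\text{as }M\to\infty\ .
\end{equation}

Both sides of~\eqref{Eqn:Weighted} are additive in $V$, so we may take $V=[\mbf{v}]_k$. Fix $M$. Let $j$ be so large that $n_j+k>M$ and that $T^{-n_j}\mbf{z}$ agrees with $\mbf{z}^*$ on $[-M,0]$. For $\mbf{x}\in V\cap\set{H}_{n_j}$, the word $w=x_{[-n_j,-n_j+M)}$ starts at $q$. Since $\mbf{x}\in\set{S}(\mbf{z})\subseteq\set{X}'$, we have $T^{-n_j}\mbf{x}\in\langle w\rangle$, and so
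\begin{equation*}
g^-(w)\leq g\big(T^{-n_j}\mbf{x}\big)\leq g^+(w)\ .
\end{equation*}
The number of points $\mbf{x}\in V\cap\set{H}_{n_j}$ that yield a given $w$ is $(A^{n_j+k-M})_{t(w),i(v_k)}$. By~\eqref{Eqn:PF},
\begin{equation}\label{Eqn:Product}
\lim_{j\to\infty}\lambda^{-n_j}\big(A^{n_j+k-M}\big)_{t(w),i(v_k)}
=\lambda^{k-M}\,r_{t(w)}\,\ell_{i(v_k)}
=r_q\,\pi(w)\,\nu_A(V)\ .
\end{equation}
Summing over the finitely many $w$ shows that the lower and upper limits of the sequence in~\eqref{Eqn:Weighted} lie between $r_q\,d_M^-\,\nu_A(V)$ and $r_q\,d_M^+\,\nu_A(V)$. Let $M\to\infty$. By~\eqref{Eqn:Sandwich}, the lemma holds with $d_g=r_q\int g\,d\pi$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{The:Conservation}}\label{Sec:6e}

Part (i) is contained in Lemmas~\ref{Lem:Subshift} and~\ref{Lem:Code}. Let $V\in\set{R}(\mbf{z})$ be non-empty. From~\eqref{Eqn:Left},
\begin{equation*}
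|V\cap\set{H}_n|\leq|\Phi V\cap\Ht_{n+N}|\ ,
\end{equation*}
so Lemma~\ref{Lem:Count} gives $\lambda_A\leq\lambda_B$. We assumed the reverse inequality, and thus $\lambda_A=\lambda_B=\lambda$.

Put $\zt^*=\Phi\mbf{z}^*$. By continuity, $T^{-n_j}\zt\to\zt^*$. Define the mark
\begin{equation*}
g(\mbf{x})=\left\{
\begin{array}{ll}
1, & \text{if }(\Phi\mbf{x})_{[-N,N)}=\tilde{z}^*_{[-N,N)}\\
0, & \text{otherwise,}
\end{array}\right.
\end{equation*}
which is a continuous function on $\set{X}'$. Let $j$ be so large that $T^{-n_j}\zt$ agrees with $\zt^*$ on $[-N,N]$. Then $g(T^{-n_j}\mbf{x})=1$ if and only if $\Phi\mbf{x}$ agrees with $\zt$ on $[-n_j-N,-n_j+N)$. We claim that, for $\mbf{x}\in\set{S}(\mbf{z})$,
\begin{equation}\label{Eqn:Mark}
\Phi\mbf{x}\in\Ht_{n_j-N}\quad\Longleftrightarrow\quad\mbf{x}\in\set{H}_{n_j}\ \text{ and }\ g\big(T^{-n_j}\mbf{x}\big)=1\ .
\end{equation}

The left side says that $\Phi\mbf{x}$ agrees with $\zt$ at all times before $-n_j+N$. This implies $g(T^{-n_j}\mbf{x})=1$, and it implies $\mbf{x}\in\set{H}_{n_j}$ by~\eqref{Eqn:Left}. Conversely, if $\mbf{x}\in\set{H}_{n_j}$, then~\eqref{Eqn:Left} gives agreement at all times before $-n_j-N$, and the mark gives agreement at the remaining $2N$ times. This proves~\eqref{Eqn:Mark}.

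As $\Phi$ is injective, \eqref{Eqn:Mark} turns a count on the output scale into a weighted count on the input scale:
\begin{equation}\label{Eqn:Change}
\big|\Phi V\cap\Ht_{n_j-N}\big|=\sum_{\mbf{x}\in V\cap\set{H}_{n_j}}g\big(T^{-n_j}\mbf{x}\big)\ .
\end{equation}
Multiply by $\lambda^{-n_j}$ and let $j\to\infty$. On the left we use~\eqref{Eqn:Count-Y} and the fact that $\tilde{z}_{-n_j+N}=\tilde{z}^*_N$. On the right we use Lemma~\ref{Lem:Weighted}. The result is
\begin{equation*}
\tilde{r}_{i(\tilde{z}^*_N)}\,\lambda^{-N}\,\nu_B(\Phi V)=d_g\,\nu_A(V)\ .
\end{equation*}
Thus (ii) holds with $C=d_g\lambda^N/\tilde{r}_{i(\tilde{z}^*_N)}$, which does not depend on $V$. Finally, $C>0$ because $\nu_B(\Phi V)>0$. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{The:Ideal}}\label{Sec:6f}

Every value of $\nu_A$ on $\set{R}(\mbf{z})$ lies in $\set{I}_A$, by~\eqref{Eqn:Nu}. Conversely, fix a vertex $i$ and an integer $k$. Since $A$ is primitive, for large $m$ there is a path of length $m-k$ from $i$ to $i(z_m)$. Hence some $\mbf{x}\in\set{S}(\mbf{z})$ has $i(x_k)=i$, and $\nu_A([\mbf{x}]_k)=\lambda^k\ell_i$.

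The values of $\nu_A$ on $\set{R}(\mbf{z})$ therefore generate $\set{I}_A$. Likewise, the values of $\nu_B$ on $\set{R}(\Phi\mbf{z})$ generate $\set{I}_B$. By Theorem~\ref{The:Conservation}, the second set of values is $C$ times the first, so $\set{I}_B=C\set{I}_A$. \hfill$\blacksquare$

%======================================================================
\section{Proof of Theorem~\ref{The:Classification} $\&$ Corollaries}\label{Sec:7}

\subsection{Proof of Theorem~\ref{The:Classification}}

Necessity is Theorem~\ref{The:Ideal}, and sufficiency is Proposition~\ref{Pro:BBM}. \hfill$\blacksquare$

\subsection{Proof of Corollary~\ref{Cor:False}}

If a $2\times2$ matrix $A$ has determinant $\pm1$, then all its integer powers are integer matrices. Since $\lambda_A^k\ell=\ell A^k$, it follows that
\begin{equation}\label{Eqn:Lattice}
\set{I}_A=\mathbb{Z}\ell_1+\mathbb{Z}\ell_2\ .
\end{equation}

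The two given matrices are primitive, with characteristic polynomial $t^2-4t-1$ and spectral radius $\lambda=2+\sqrt5$. Let $\varphi=(1+\sqrt5)/2$, so that $\lambda=2\varphi+1$. Their positive left eigenvectors are multiples of $(\lambda,1)$ and $(\varphi,1)$ respectively. Up to scaling,
\begin{equation*}
\set{I}_A=\mathbb{Z}+\mathbb{Z}\sqrt5\qquad\text{and}\qquad\set{I}_B=\mathbb{Z}+\mathbb{Z}\varphi\ .
\end{equation*}
The second group is closed under multiplication by $\varphi$, because $\varphi^2=\varphi+1$. The first is not, because it contains $1$ but not $\varphi$. Scaling does not affect this property, so the left ideal classes differ. Theorem~\ref{The:Ideal} completes the proof. \hfill$\blacksquare$

\subsection{Proof of Corollary~\ref{Cor:Many}}

For positive integers $a_1,\ldots,a_n$, let
\begin{equation*}
M(a_1,\ldots,a_n)=\begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_n&1\\1&0\end{pmatrix}\ .
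\end{equation*}
This matrix is primitive and has determinant $\pm1$. Right multiplication by $M(a)$ changes the ratio $\theta$ of the two entries of a positive row vector into $a+1/\theta$. For the left eigenvector of $M(a_1,\ldots,a_n)$, the ratio $\ell_1/\ell_2$ is therefore the purely periodic continued fraction with period $a_n,\ldots,a_1$.

Suppose that two such matrices give entropy conjugate shifts. By Theorem~\ref{The:Ideal}, their groups~\eqref{Eqn:Lattice} are proportional. The two ratios are then related by a linear fractional map from $GL_2(\mathbb{Z})$, so their continued fractions have a common tail by Serret's theorem~\cite[Thm.~175]{HW}.

For (i), take $M(2^j,2^{2k-j})$ with $j=1,\ldots,k$. All these matrices have trace $4^k+2$ and determinant $1$. They have the same eigenvalues, and hence the same entropy and periodic point counts. The sets $\{2^j,2^{2k-j}\}$ are distinct, so no two of the continued fractions have a common tail.

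For (ii), we have $A=M(4,1,3)$. Reversing time shows that $(\set{X}_A,T^{-1})$ is topologically conjugate to the shift of the transposed matrix $M(3,1,4)$. In one of the two continued fractions the digit $1$ is always followed by $4$, and in the other by $3$. They have no common tail. \hfill$\blacksquare$

\subsection{Proof of Corollary~\ref{Cor:Sofic}}

In this subsection, $\set{X}$ and $\set{Y}$ are mixing sofic shifts of positive entropy. For a word $w$ of $\set{X}$, let $\set{X}(w)$ be the invariant Borel set of points in which $w$ occurs at infinitely many positive times. The complement is a countable union of shifts of the set of points whose future omits $w$. The number of words of $\set{X}$ that omit $w$ has exponential growth rate less than $h(\set{X})$~\cite[Cor.~4.4.9]{LM}. Hence
\begin{equation}\label{Eqn:Tail}
h\big(\set{X}\setminus\set{X}(w)\big)<h(\set{X})\ .
\end{equation}

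\begin{lemma}\label{Lem:Restrict}
{\em If $\Phi:\set{X}'\to\set{Y}'$ is an entropy conjugacy from $\set{X}$ to $\set{Y}$, then so is its restriction to $\set{X}'\cap\set{X}(w)$.}
\end{lemma}

\medskip

\begin{IEEEproof}
By~\eqref{Eqn:Tail}, the complement of $\set{X}'\cap\set{X}(w)$ has entropy less than $h(\set{X})$. In particular, some $\mbf{x}\in\set{X}'$ contains $w$. By the continuity of $\Phi^{-1}$ at $\Phi\mbf{x}$, there is a word $u$ of $\set{Y}$ such that each occurrence of $u$ in a point $\mbf{y}\in\set{Y}'$ forces an occurrence of $w$ in $\Phi^{-1}\mbf{y}$ at a fixed offset. The image of the restriction is an invariant Borel set that contains $\set{Y}'\cap\set{Y}(u)$. Its complement has entropy less than $h(\set{Y})$, by~\eqref{Eqn:Tail} applied to $\set{Y}$.
\end{IEEEproof}

\medskip

Let $P:\set{X}_A\to\set{X}$ be the label map of the left Fischer cover of $\set{X}$, and let $m$ be the word described before the corollary. An occurrence of $m$ determines the vertex at which it begins, and the labels then determine every earlier edge. Thus $P$ restricts to a shift-commuting homeomorphism from $P^{-1}\set{X}(m)$ onto $\set{X}(m)$. A path is determined by its label and its terminal vertex, so each word of $\set{X}$ has boundedly many lifts. Lifting and projecting covers gives
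\begin{equation}\label{Eqn:Cover}
h(P^{-1}E)\leq h(E)\qquad\text{and}\qquad h(PF)\leq h(F)
\end{equation}
for $E\subseteq\set{X}$ and $F\subseteq\set{X}_A$. In particular, $h(\set{X}_A)=h(\set{X})$.

Suppose that $\Phi:\set{X}'\to\set{Y}'$ is an entropy conjugacy from $\set{X}$ to $\set{Y}$. By Lemma~\ref{Lem:Restrict}, we may assume that $\set{X}'\subseteq\set{X}(m)$. By~\eqref{Eqn:Cover}, the map $\Phi\circ P$ on $P^{-1}\set{X}'$ is then an entropy conjugacy from $\set{X}_A$ to $\set{Y}$.

Conversely, suppose that $\Phi:\set{X}_A'\to\set{Y}'$ is an entropy conjugacy from $\set{X}_A$ to $\set{Y}$. Applying Lemma~\ref{Lem:Restrict} to a path labelled $m$, we may assume that $\set{X}_A'\subseteq P^{-1}\set{X}(m)$. The complement of $P\set{X}_A'$ lies in $P(\set{X}_A\setminus\set{X}_A')$. By~\eqref{Eqn:Cover}, the map $\Phi\circ P^{-1}$ on $P\set{X}_A'$ is an entropy conjugacy from $\set{X}$ to $\set{Y}$.

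We may therefore replace $\set{X}$ by its left Fischer cover without changing whether an entropy conjugacy exists. By symmetry, we may then replace $\set{Y}$ as well. The corollary now follows from Theorem~\ref{The:Classification}. \hfill$\blacksquare$

%======================================================================
\end{document}
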